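\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Main Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\F}{\mathbb F}

\title{Shellability is NP-complete for constructible spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Benedetti and Menara recently found a constructible $3$-sphere that is not shellable. We prove that for every $d\ge3$ it is NP-complete to decide whether a constructible $d$-sphere is shellable, even if the sphere is flag, balanced, and a union of three shellable balls. In particular, there are flag and balanced spheres that are constructible but not shellable. The result also determines the complexity of shellability for spheres, which was left open by Pat\'ak and Tancer.
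\end{abstract}
\maketitle

\section{Introduction}

Every shellable sphere is constructible. The converse resisted for a long time, because the usual way to prevent a shelling, a complicated knot with few edges, also prevents a construction~\cite{Lic,EH,HS}. It was disproved very recently by Benedetti and Menara~\cite{BM}, who gave a constructible unshellable $3$-sphere on $13$ vertices, and derived from it examples in all dimensions $d\ge3$. It is then natural to ask which constructible spheres are shellable.

The algorithmic side of this question goes back to Danaraj and Klee~\cite{DK1,DK2}. Shellability is NP-complete for $2$-dimensional complexes, by Goaoc, Pat\'ak, Pat\'akov\'a, Tancer and Wagner~\cite{GPPTW}, and for $3$-balls, by Pat\'ak and Tancer~\cite{PT}. The case of spheres, and even that of pseudomanifolds without boundary, is stated as open in~\cite[Sec.~1]{PT}. In this paper we show that the problem is hard already for constructible spheres.

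For this, obstructions are not enough: we also need to shell spheres that contain many prescribed knots. Our tool is a planar one. A \emph{net} is a system of arcs on $S^2$, called \emph{rods}, which may cross as in a knot diagram and may end on one another at \emph{joints} (Definition~\ref{def:net}). The \emph{graph} of the net has the rods as vertices and the joints as edges.

\begin{mainthm}[Theorem~\ref{thm:net}]\label{thm:A}
From any net one can compute in polynomial time a $3$-sphere $S$, whose $1$-skeleton contains the graph $G$ of the net, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Every knot or link in $G$ has the type shown in the drawing.
\item If the rods can be directed so that the drawing, with crossings regarded as vertices, has no directed cycle, then $S$ is shellable.
\item If $G$ is bipartite, then $S$ is flag and balanced.
\end{enumerate}
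\end{mainthm}

There is a companion to (ii) for constructibility, in which the drawing is cut into three regions and each region is directed on its own. A shelling thus asks for one global choice of directions, while a construction gets by with unrelated local choices. We use this difference to encode satisfiability.

\begin{mainthm}[Theorem~\ref{thm:hard}]\label{thm:B}
Fix $d\ge3$. From any $3$-CNF formula $\varphi$ one can compute in polynomial time a $d$-sphere $S_\varphi$ such that:
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $S_\varphi$ is flag, balanced and constructible, and its facets split into three shellable balls;
\item $S_\varphi$ is shellable if and only if $\varphi$ is satisfiable.
\end{enumerate}
Hence shellability is NP-complete for $d$-spheres, and remains so for the spheres as in \textup{(a)}.
\end{mainthm}

This strengthens the separation of~\cite[Main Theorem~B]{BM} in two ways. First, unsatisfiable formulas give constructible unshellable spheres that are flag and balanced, in each dimension $d\ge3$ (Corollary~\ref{cor:flag}). The examples of~\cite{BM} are much smaller than ours, but they are not flag, as they rely on two empty triangles. Second, unless $\mathrm{NP}=\mathrm{coNP}$, no family of efficiently checkable obstructions accounts for all constructible unshellable spheres (Corollary~\ref{cor:conp}).

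The ``only if'' part of (b) owes two ideas to~\cite{BM}. One is that a knot with as few edges as possible forces its edges to be alternately early and late in any shelling. The other is the use of a cyclic chain of $3$-twisted tangles, whose complexity is detected modulo $3$. We read the two possible alternations on such a knot as the two values of a variable. A clause is a connected sum of four of these knots, with two edges more than the minimum. This slack is just enough to allow every combination of values except two.

\section{Known facts on shellings and knots}\label{sec:known}

Balls and spheres are PL and, unless they are cells of a cell complex, triangulated. A \emph{shelling} of a pure $d$-complex is an order $F_1,\dots,F_N$ of its facets such that, whenever $j<i$, the face $F_j\cap F_i$ lies in a $(d-1)$-face of the form $F_h\cap F_i$ with $h<i$. The \emph{constructible} $d$-complexes are obtained from $d$-simplices by repeatedly taking the union of two that intersect in a constructible $(d-1)$-complex. A $d$-complex is \emph{flag} if every clique of its graph is a face, and \emph{balanced} if its graph is $(d+1)$-colorable.

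A \emph{partial shelling} of a sphere is a shelling of a subcomplex spanned by some of its facets. If this subcomplex is proper, it is a ball, and a shelling induces a shelling of $\lk\sigma$ for each face $\sigma$~\cite[Sec.~11]{Bjo}. The stellar subdivision of an edge preserves shellability~\cite{PB} and flagness~\cite{LN}.

The next two lemmas are standard in spirit; the first is a form of extendable shellability in dimension two~\cite{DK1}. We include proofs of the versions we need.

\begin{lemma}\label{lem:disks}
Let $D_1\subseteq\dots\subseteq D_r$ be disks that are subcomplexes of a $2$-sphere $J$. Then $J$ has a shelling in which every $D_i$ is an initial segment.
\end{lemma}
\begin{proof}
Extend the chain so that it starts with a triangle and ends with the complement of a triangle. It suffices to show that for disks $D\subsetneq D'$, some triangle of $D'$ meets $D$ in exactly one edge or exactly two edges. Suppose not. Then every triangle $\tau\not\subseteq D$ of $D'$ with an edge in $D$ meets $D$ in that edge and the opposite vertex. So $J\setminus(D\cup\tau)$ has two components, and one of them lies in $D'$, because $J\setminus D'$ is connected. Choose $\tau$ and such a component $O$ with as few triangles as possible. The boundary of $O$ consists of an edge of $\tau$ and an arc of $\partial D$. A triangle of $\overline O$ with an edge on this arc cuts off a smaller component, a contradiction.
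\end{proof}

\begin{lemma}\label{lem:three}
If the facets of a $3$-sphere $S$ split into three shellable balls $W_1,W_2,W_3$, then $S$ is constructible.
\end{lemma}
\begin{proof}
The complex $W=W_2\cup W_3$ is the closed complement of $W_1$, so it is a ball~\cite[Ch.~3]{RS}, and $W\cap W_1$ is a $2$-sphere. Put $D=W_2\cap W_3$; it lies in $\partial W_2$ and in $\partial W_3$. Let $\sigma$ be a face of $D$ with $-1\le\dim\sigma\le1$. Since $\lk_{W_2}\sigma$ and $\lk_{W_3}\sigma$ are balls, Mayer--Vietoris gives
\[
\widetilde H_i(\lk_D\sigma)\cong\widetilde H_{i+1}(\lk_W\sigma)\qquad(i\ge-1).
\]
Here $\lk_W\sigma$ is a ball or a sphere of dimension $2-\dim\sigma$, and is a ball for $\sigma=\varnothing$. So $D$ is acyclic, each edge of $D$ lies in a triangle of $D$, and $\lk_Dv$ is nonempty and connected for each vertex $v$. As a subcomplex of the $2$-sphere $\partial W_2$, the complex $D$ is therefore an acyclic surface, that is, a disk. Disks and $2$-spheres are shellable, so $W$ and then $S$ are constructible.
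\end{proof}

A \emph{link} in a graph is a union of vertex-disjoint cycles. For a link $L$ in a $3$-sphere $S$, let $r(L)$ be the least number of generators of $\pi_1(S\setminus L)$. A \emph{coloring} of a link diagram assigns elements of $\F_3$ to its arcs so that at each crossing the colors of the two lower arcs add up to twice the color of the upper arc~\cite{Fox}.

\begin{lemma}\label{lem:fox}
If a diagram of $L$ has at least $3^c$ colorings, then $r(L)\ge c$.
\end{lemma}
\begin{proof}
Colorings correspond to the homomorphisms from $\pi_1(S\setminus L)$ to the symmetric group on three letters that send the Wirtinger generators to transpositions. They all have the same composition with the sign, so each group element has at most three possible images. Hence there are at most $3^{r(L)}$ colorings.
\end{proof}

Call a subgraph $G$ of a $3$-sphere \emph{sparse} if no facet contains two edges of $G$. Given a shelling $F_1,\dots,F_N$, let $\delta(g)$ be the index of the last facet that contains the edge $g$. On the edges of a sparse graph, $\delta$ is injective. An edge of a sparse link $L$ is a \emph{dip} of $L$ if its value of $\delta$ is smaller than those of both adjacent edges of $L$.

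\begin{proposition}[essentially Benedetti--Menara]\label{prop:dips}
For every shelling of a $3$-sphere $S$, a sparse link $L$ in $S$ has at least $r(L)$ dips.
\end{proposition}

This follows from the bound on the bridge number in~\cite[Lemma~3.1(c)]{BM}, applied to the reversed shelling. That bound rests on~\cite{EH}. Since we only need the group, we can give a direct argument.

\begin{proof}
Put $B_i=F_1\cup\dots\cup F_i$ and $M_i=B_i\setminus L$. Let $\Gamma_i$ be the image of $\pi_1(M_i)$ in $\pi_1(S\setminus L)$, with base point inside $F_1$. Each set $F_i\setminus L$ is convex, so each $M_i$ is connected and $\Gamma_1$ is trivial. For $i>1$ let $A_i=F_i\cap B_{i-1}$, a union of triangles of $F_i$. If $A_i\setminus L$ is connected, then $\Gamma_i=\Gamma_{i-1}$ by van Kampen's theorem.

Suppose that $A_i\setminus L$ is disconnected. Since $F_i$ has at most one edge in $L$, the complex $A_i$ consists of two triangles whose common edge $g$ is in $L$. The path $\lk_{B_{i-1}}g$ contains both ends of the edge of $F_i$ opposite to $g$, so this edge closes it to the cycle $\lk_Sg$. Thus $\delta(g)=i$. Let $\alpha$ be any path in $F_i\setminus L$ between the two components of $A_i\setminus L$. By van Kampen's theorem, $\Gamma_i$ is generated by $\Gamma_{i-1}$ and one loop, made of $\alpha$ and two paths in $M_{i-1}$.

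It remains to show that this loop is redundant if $g$ is not a dip. In that case some edge $g'$ of $L$ shares a vertex $v$ with $g$ and has $\delta(g')<i$. Let $\Sigma$ be a small copy of $\lk_Sv$ around $v$. It meets $L$ in two points, $z\in g$ and $z'\in g'$. The set $\Sigma\cap B_{i-1}$ is a disk with $z$ on its boundary and $z'$ in its interior. So $\Sigma\cap M_{i-1}$ is connected and contains a small circle around $z'$, which generates the fundamental group of the annulus $\Sigma\setminus L$. Choose $\alpha$ inside $\Sigma$. Then $\alpha$ is homotopic in $\Sigma\setminus L$, with fixed ends, to a path in $M_{i-1}$. Hence $\Gamma_i=\Gamma_{i-1}$.

So $\Gamma_N=\pi_1(S\setminus L)$ has a generating set with at most one element for each dip.
\end{proof}

\section{Proof of Main Theorem A}\label{sec:A}

\begin{definition}\label{def:net}
A \emph{net} is a finite graph $H$ embedded in $S^2$, with its edges partitioned into simple paths, called \emph{rods}, such that each vertex lies on one or two rods. Each vertex on two rods is of one of the following kinds.
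\begin{itemize}[nosep]
\item A \emph{crossing}: the two rods cross there transversally, and one is marked as the upper one.
\item A \emph{joint}: one of the two rods, marked as the \emph{guest}, ends there. The other rod, the \emph{host}, may or may not end there.
\end{itemize}
We require that two rods with a common joint have no other common vertex. The simple graph $G(H)$ has the rods as vertices and the joints as edges.
\end{definition}

A link $L$ in $G(H)$ determines a link diagram $H_L\subseteq H$: on each rod that is a vertex of $L$, keep the part between its two joints in $L$.

An \emph{orientation} of $H$ is a choice of a direction for each rod. It makes $H$ a directed graph. Note that a directed path may change rod at crossings as well as at joints. The orientation is \emph{acyclic} if there is no directed cycle.

A \emph{division} for $H$ is a covering of $S^2$ by three compact polygonal regions $R_1,R_2,R_3$ with disjoint interiors, such that $R_3$ is a disk, and the union of the three boundaries avoids the vertices of $H$ and meets each edge at most once, transversally. The regions $R_1$ and $R_2$ may be disconnected or empty. An orientation \emph{drains} $R_i$ if no edge is directed from outside $R_i$ into $R_i$, and no directed cycle lies in $R_i$.

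\begin{theorem}\label{thm:net}
Let a net $H$ and a division for it be given as subcomplexes of a triangulation of $S^2$ with $N$ triangles, the edges of $H$ being edge paths. One can compute in polynomial time a $3$-sphere $S$ with $O(N)$ facets, containing $G(H)$ as a sparse subgraph, such that:
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item every link $L$ in $G(H)$, viewed as a link in $S$, has the diagram $H_L$;
\item if $H$ has an acyclic orientation, then $S$ is shellable;
\item if each $R_i$ is drained by some orientation, which may depend on $i$, then the facets of $S$ split into three shellable balls, and $S$ is constructible;
\item if $G(H)$ is bipartite, then $S$ is flag and balanced.
\end{enumerate}
\end{theorem}

The plan is to thicken the drawing to a cell decomposition of $S^3$, to subdivide barycentrically, and to shrink each rod to a vertex.

Let $\Pi$ be the second barycentric subdivision of the given triangulation, and regard $H$ from now on as a subgraph of $\Pi$. Every subcomplex of the given triangulation becomes an induced subcomplex of $\Pi$. In particular each rod is an induced path, and two rods with a common joint form an induced tree. No two crossings or joints are adjacent in $\Pi$. Put a vertex of $\Pi$ into the set $U_i$ if $i$ is the largest index such that $R_i$ contains it. An orientation that drains $R_i$ has no edge entering $U_i$ and no directed cycle inside $U_i$.

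The \emph{tile} $x^*$ of a vertex $x$ of $\Pi$ is its dual $2$-cell. Two tiles share a side if their vertices are adjacent, and are disjoint otherwise. The tiles of $U_3$ form a regular neighborhood $R$ of $R_3$, so $R$ is a disk.

Write $S^3$ as the union of $S^2\times[0,1]$, a bottom ball $Z_1$, and a top ball. Cut the top ball along a disk with boundary $\partial R\times\{1\}$ into two balls: $Z_3$, which covers $R$, and $Z_2$, which covers the other tiles. We call $Z_1,Z_2,Z_3$ the \emph{caps}; the cap $Z_1$ covers all tiles from below. Over each vertex $x$ that is not a crossing take the \emph{prism} $x^*\times[0,1]$. Over each crossing take two prisms, $x^*\times[0,\frac12]$ and $x^*\times[\frac12,1]$. The caps and prisms are the $3$-cells of a regular cell decomposition $X$ of $S^3$. Its $2$-cells are the horizontal faces of the prisms, the rectangles in which prisms over adjacent vertices meet, and $Z_2\cap Z_3$.

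Let $p=x_0x_1\cdots x_r$ be a rod. Let $u_i$ be the prism over $x_i$; at a crossing, take the upper prism if $p$ is the upper rod, and the lower prism otherwise. The $2$-cells $E_i=u_{i-1}\cap u_i$ are the \emph{gates} of $p$. From the sequence
\[
u_0,\ E_1,\ u_1,\ \dots,\ E_r,\ u_r
\]
delete $u_0$ if $p$ is a guest at $x_0$, and delete $u_r$ if $p$ is a guest at $x_r$. The remaining cells are the \emph{members} of $p$. No cell is a member of two rods. Since $p$ is an induced path, $u_i\cap u_j=\varnothing$ for $|i-j|\ge2$. It follows that the union of the members of $p$ is a ball, the \emph{body} of $p$, and that
\begin{equation}\label{eq:interval}
\text{the intersection of two members of $p$ lies in every member between them.}
\end{equation}
At a joint, the bodies of the host and of the guest meet exactly in the terminal gate of the guest, because the two rods form an induced tree. We call this $2$-cell the \emph{gate of the joint}.

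Let $T=\sd X$ be the barycentric subdivision. Its vertices are the cells of $X$; call them \emph{low} in dimensions $0,1$ and \emph{high} in dimensions $2,3$. Each facet of $T$ is a join $\rho*\eta$ of a low edge and a high edge. The members of a rod $p$ form an induced path of high edges, the \emph{spine} of $p$. Let $\pi$ be the map that identifies the vertices of each spine to one vertex, named after the rod, and put
\[
S_0=\{\pi(\sigma):\sigma\in T\}.
\]
A high edge \emph{survives} if it is not in a spine, and a facet survives if its high edge does. A surviving high edge $\{E,u\}$, with $E\subset u$, is of one of two kinds.
\begin{itemize}[nosep]
\item $E$ is the gate of a joint, and $u$ is the prism over the joint. The image is the corresponding edge of $G(H)$.
\item $E$ is not a gate. Then the two $3$-cells containing $E$ are not members of the same rod, so they have different images.
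\end{itemize}
Two rods share at most one joint. Hence distinct surviving high edges have distinct images, and so do distinct surviving facets.

\begin{lemma}\label{lem:sphere}
The complex $S_0$ is a $3$-sphere, whose facets are the images of the surviving facets. The subgraph $G(H)$ is sparse, and every link $L$ in it has the diagram $H_L$.
\end{lemma}
\begin{proof}
Suppose that the high edge of a facet $\rho*\eta$ is in the spine of $p$. The cycle $\lk_T\rho$ must leave this spine, and it does so along a surviving edge. So $\pi(\rho*\eta)=\rho*p$ lies in the image of a surviving facet. This identifies the facets of $S_0$. Each has just two high vertices, so $G(H)$ is sparse.

Regard each $3$-cell that is not a member of a rod as a body on its own. Let $T'$ be the triangulation of $S^3$ that agrees with $T$ on the boundaries of the bodies and is a cone inside each body; the apex in the body of a rod $p$ is again called $p$. If $E$ is the gate of a joint of $p$ and $q$, the star of the vertex $E$ in $T'$ is $E*\partial(pq)*\sd\partial E$. Replacing each of these stars by $pq*\sd\partial E$ gives exactly the facets of $S_0$. So $T'$ is obtained from $S_0$ by subdividing all edges of $G(H)$, and $S_0$ is a $3$-sphere.

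In $T'$, the link $L$ meets the body of each of its rods in the cone over the centers of two gates of joints. This is an unknotted spanning arc. In $T$, the same two points are connected by an arc that follows the spine. This second arc runs through a chain of prisms and meets each in a cone over two boundary points, and the rest of the body consists of at most two balls attached along disks that miss the arc. So it is unknotted too. Hence a homeomorphism of the body, fixed on the boundary, takes one arc to the other~\cite[Ch.~4]{RS}. Together these homeomorphisms take $L$ to a link in $S^2\times[0,1]$ that projects to $H_L$, with the prescribed crossings.
\end{proof}

\begin{lemma}\label{lem:sweep}
Let $Z$ be a cap, and let $U$ be a set of vertices of $\Pi$ whose tiles are covered by $Z$. Suppose that some orientation of $H$ has no edge entering $U$ and no directed cycle inside $U$. Then the surviving facets in $Z$ and in the prisms over $U$ can be ordered so that their images form a partial shelling of $S_0$. If $Z=Z_1$ and $U$ is the set of all vertices, then $S_0$ is shellable.
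\end{lemma}
\begin{proof}
We first build a partial shelling of $T$, and then show that $\pi$ preserves it.

\smallskip
\noindent\emph{Step 1: a partial shelling of $T$.} Order $U$ linearly so that all directed edges inside $U$ go forward. List $Z$, and then the prisms over $U$ in this order; at a crossing, list the prism nearer to $Z$ first. Each listed prism $u$ meets the union of the earlier cells in a disk $D_u$. Indeed, the intersection consists of the horizontal face of $u$ nearer to $Z$, together with the full vertical sides of $u$ over some sides of its tile. In the situation of the last sentence of the lemma, we append $Z_2$ and $Z_3$ to the list. Then $D_{Z_2}$ is a disk and $D_{Z_3}=\partial Z_3$.

Order the members of each rod along its direction. Suppose that a listed prism $u$ is a member of a rod, and let $E^-$ and $E^+$ be the members just before and just after it, when they exist. Since no edge enters $U$, the prism on the other side of $E^-$ is listed before $u$. The prism on the other side of $E^+$ is listed after $u$ or not at all. So
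\[
E^-\ \subseteq\ D_u\ \subseteq\ \overline{\partial u\setminus E^+}.
\]
For every listed cell $u$, use Lemma~\ref{lem:disks} to shell $\sd\partial u$ so that those of these three sets that are defined are initial segments. Replace $u$ in the list by the facets $u*\tau$, with the triangles $\tau$ in this order.

If $\tau$ is the first triangle and $u\ne Z$, the facet $u*\tau$ meets the earlier facets in $\tau$. For any later triangle, let $\tau^-$ be its intersection with the earlier triangles of $\sd\partial u$. Then $u*\tau$ meets the earlier facets in $\tau\cup(u*\tau^-)$ if $\tau\subseteq D_u$, and in $u*\tau^-$ otherwise. All these complexes are pure of dimension $2$, so the list is a partial shelling of $T$.

\smallskip
\noindent\emph{Step 2: the list moves along each spine.} Let $y$ be a member of a rod, and $y^+$ the next member. Say that a facet of $T$ has type $1$ if it contains $y$ but not $y^+$, type $2$ if it contains both, and type $3$ if it contains $y^+$ but not $y$. Then:
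\begin{enumerate}[label=\textup{(M\arabic*)}]
\item A listed facet of type $2$ or $3$ is preceded in the list by all facets of $T$ of smaller type.
\item If a listed facet $F$ contains a member $y$ but not the member just before $y$, then every facet of $T$ that contains an earlier member of the same rod is listed before $F$.
\end{enumerate}
To see (M1), suppose first that $y$ is a gate. Then the facets of type $2$ are the first ones of the prism $y^+$, those of type $3$ are its other facets, and those of type $1$ lie in the prism on the other side of $y$. Suppose next that $y$ is a prism. Then the facets of type $2$ are its last ones, those of type $1$ are its other facets, and those of type $3$ lie in the prism on the other side of $y^+$. In both cases (M1) holds because, if the prism after a gate is listed, the prism before that gate is listed earlier.

For the member $y^-$ just before $y$, statement (M2) is part of (M1). A facet containing $y^-$ and $y$ does not contain the member before $y^-$, so (M2) follows by induction along the spine.

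\smallskip
\noindent\emph{Step 3: passing to $S_0$.} A surviving facet contains at most one member of each rod, so (M2) applies to it. Let $F'=\rho'*\eta'$ and $F=\rho*\eta$ be surviving facets, with $F'$ listed before $F$. We must find a surviving facet before $F$ whose image meets $\pi F$ in a triangle containing $\pi F'\cap\pi F$.

We claim first that some facet $F''$ listed before $F$, surviving or not, satisfies
\begin{equation}\label{eq:lift}
\pi F'\cap\pi F\ \subseteq\ \pi(F''\cap F).
\end{equation}
If $\pi\eta'\cap\pi\eta=\pi(\eta'\cap\eta)$, take $F''=F'$. Otherwise $\eta'\neq\eta$, so $\pi\eta'\ne\pi\eta$, and $\pi\eta'\cap\pi\eta$ is a single rod, with distinct members $y'\in\eta'$ and $y\in\eta$. By (M2) applied to $F'$, the member $y'$ comes before $y$. Let $y^-$ be the member just before $y$. The cells of $\rho'\cap\rho$ lie in $y'\cap y$, hence in $y^-$ by~\eqref{eq:interval}. So $(\rho'\cap\rho)*\{y^-,y\}$ is a face of $T$. Any facet $F''$ containing it satisfies~\eqref{eq:lift}, and is listed before $F$ by (M2).

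By Step 1, we may now assume that $F''\cap F$ is a triangle. If $F''$ survives, we are done. If not, $F''$ and $F$ have different high edges. So $F''\cap F=\rho*y$ for some $y\in\eta$, and the high edge of $F''$ joins $y$ to an adjacent member of the same rod. By (M1) this cannot be the member after $y$, so it is the member $y^-$ before $y$. Walk along the cycle $\lk_T\rho$ from $y$ through $y^-$, and let $\eta^*$ be the first edge that is not in the spine. It survives, and it contains a member earlier than $y$. By (M2), the facet $\rho*\eta^*$ is listed before $F$. Its image contains the triangle $\pi(\rho*y)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}]
By Lemma~\ref{lem:sphere}, the sphere $S_0$ satisfies (a), and by the last sentence of Lemma~\ref{lem:sweep} it satisfies (b). For (c), apply Lemma~\ref{lem:sweep} to the three pairs $(Z_i,U_i)$. Each $3$-cell of $X$ is used exactly once, and all facets in the caps survive. So the facets of $S_0$ split into three nonempty partial shellings, and Lemma~\ref{lem:three} applies. If $G(H)$ is not bipartite, we take $S=S_0$.

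Suppose that $G(H)$ is bipartite. We show that $S_0$ is flag. Every high edge of $S_0$ outside $G(H)$ contains a $2$-cell $E$ that is not a gate. Such an $E$ has exactly two high neighbors, which correspond to the two bodies containing it. They are not adjacent, since the bodies of two rods with a common joint meet only in a gate. So a clique of $S_0$ has at most two high vertices.

For a high vertex $z$ of $S_0$, let $N_z$ be the union of the cells in $\pi^{-1}(z)$. A low cell is adjacent to $z$ exactly if it lies in $N_z$. The low vertices of a clique form a chain $\rho$ of cells. If $z$ is the only high vertex of the clique, then the cells of $\rho$ lie in one cell of $\pi^{-1}(z)$, so the clique is a face. If there are two high vertices $z,z'$, let $\{E,u\}$ be the surviving edge that maps to $zz'$. For both kinds of surviving edges we have $N_z\cap N_{z'}=E$. So the cells of $\rho$ lie in $E$, and the clique is the face $\pi(\rho*\{E,u\})$.

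Now color the low vertices by their dimension. Color the rods with $2$ and $3$ according to the bipartition, and the remaining $3$-cells with $3$. Let $E$ be a $2$-cell that is not a gate, with high neighbors $z,z'$. If they have the same color, give $E$ the other color in $\{2,3\}$. If not, subdivide the edge $Ez$, give $E$ the color of $z$, and give the new vertex the color of $z'$. The link of a high edge has only low vertices, so this is a proper $4$-coloring of the resulting sphere $S$. Edge subdivisions preserve flagness, and the shellability of the sphere or of the three balls. No edge of $G(H)$ was subdivided, so $S$ satisfies (a)--(d).

Finally, $X$ has $O(N)$ chains of cells, and each facet of $S_0$ was subdivided at most once. So $S$ has $O(N)$ facets, and all steps of its definition take polynomial time.
\end{proof}

\section{Proof of Main Theorem B}\label{sec:B}

Let $\varphi$ be a $3$-CNF formula with $m\ge1$ clauses in the variables $x_1,\dots,x_{n-1}$. By the usual padding, we may assume that each clause involves three distinct variables. Add a new variable $x_n$ to every clause, as a fourth, positive, literal. We say that an assignment \emph{splits} a clause if its four literals do not all have the same value. This is a standard device: $\varphi$ is satisfiable if and only if some assignment splits all clauses. Indeed, negating all variables preserves splitting, so we may assume that $x_n$ is false.

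We draw a net $H_\varphi$ on a vertical cylinder, completed to $S^2$ by a top disk and a bottom disk. Put $k=16m$.

Each variable gets a \emph{ring} around the cylinder, and the $n$ rings are stacked one above the other. A ring has $k$ \emph{columns}, indexed modulo $k$ from left to right. Each column is a vertical $2$-strand braid with three half-twists in the same sense; its two lower ends are its \emph{feet}. The space between columns $j$ and $j+1$ is \emph{gap} $j$. For $j\ne0$, gap $j$ contains two horizontal strands. One joins the upper right end of column $j$ to the upper left end of column $j+1$. The other, called $s_j$, joins the right foot of column $j$ to the left foot of column $j+1$. In gap $0$ the two strands are made to cross once instead.

Since $k$ is even, without this last crossing the ring would be the pretzel link $P(3,\dots,3)$, with two components that each pass once through every gap. With the crossing it is a knot, which goes twice around the cylinder. Declare the $2k$ feet to be joints. They cut the knot into $2k$ rods, two for each gap $j$, and both of these lead from a foot of column $j$ to a foot of column $j+1$. At each foot, the host is the rod that climbs the column, and the guest is the rod that leaves sideways.

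Each clause $C$ gets its own \emph{sector}, made of the columns $16c+1,\dots,16c+16$ of all rings, for some $c$. Inside a sector we number columns and gaps by $1,\dots,16$. On the four rings of the variables of $C$, from bottom to top, we select the rods $s_5,s_6,s_5,s_6$ of this sector. These are the \emph{sites} of $C$. One end of a site is a foot of an even column, and the other is a foot of an odd column. The \emph{entrance} of the site is the even end if the literal is positive, and the odd end if it is negative.

In the sector of $C$ we draw a simple closed curve $\gamma_C$ (Figure~\ref{fig:site}). It starts below the lowest ring and climbs past the rings one by one, moving sideways between them as needed.
\begin{itemize}[nosep]
\item At a ring with no site of $C$, it goes straight up through gap $5$.
\item At a ring with a site $s_j$ of $C$, it reaches the entrance from below, follows the site, and leaves the other end downwards. It goes on below the ring in the same horizontal direction, and then goes straight up through gap $j+3$ or $j-3$, according to this direction.
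\end{itemize}
After the highest ring it comes straight down through gap $12$ of all rings, and closes up. Whenever it goes through a gap, it passes under both strands.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}
\draw[line width=1.6pt] (9.25,-1.1)--(9.25,0)--(10.55,0)--(10.55,-.6)--(15.3,-.6)--(15.3,-.12);
\draw[line width=1.6pt] (15.3,.12)--(15.3,1.08);
\draw[line width=1.6pt,->] (15.3,1.32)--(15.3,1.9);
\foreach \c in {4,...,9}{
 \foreach \h in {0,0.4,0.8}{
  \draw (1.8*\c+.25,\h)--(1.8*\c-.25,\h+.4);
  \fill[white] (1.8*\c,\h+.2) circle (.08);
  \draw (1.8*\c-.25,\h)--(1.8*\c+.25,\h+.4);}
 \fill (1.8*\c-.25,0) circle (.07);
 \fill (1.8*\c+.25,0) circle (.07);
 \node[font=\scriptsize] at (1.8*\c,1.45) {$\c$};}
\foreach \c in {4,...,8}{
 \draw (1.8*\c+.25,0)--(1.8*\c+1.55,0);
 \draw (1.8*\c+.25,1.2)--(1.8*\c+1.55,1.2);}
\foreach \h in {0,1.2}{\draw (6.4,\h)--(6.95,\h); \draw (16.45,\h)--(17,\h);}
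\node[font=\small] at (9.9,.25) {$s_5$};
\node[font=\small] at (12.9,-.88) {$\gamma_C$};
\end{tikzpicture}
\caption{Columns $4$ to $9$ of a ring, with the curve $\gamma_C$ in bold. The dots are joints. The site $s_5$ is entered at its odd end, so the literal is negative.}
\label{fig:site}
\end{figure}

Removing the four sites from $\gamma_C$ leaves four arcs, the \emph{connectors} of $C$. On each connector choose an interior point that is not a crossing, and make it a joint, with either choice of guest. It cuts the connector into two halves. Each half starts at a foot, and we append it to the host of that foot, which thereby becomes a longer rod. This completes the definition of $H_\varphi$.

Call a gap of a ring \emph{marked} if it contains a site or if a connector goes through it. In each sector, the marked gaps of a ring form one of the sets $\{5,12\}$, $\{2,5,12\}$, $\{5,8,12\}$, $\{3,6,12\}$, $\{6,9,12\}$. Hence
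\begin{equation}\label{eq:far}
\text{any two marked gaps of a ring are at distance at least $3$.}
\end{equation}

\begin{lemma}\label{lem:isnet}
$H_\varphi$ is a net, and $G(H_\varphi)$ is bipartite.
\end{lemma}
\begin{proof}
Within a ring, rods of adjacent gaps can meet only in the column between them, and the guest at a foot does not enter that column. So a ring alone is a net. Each rod is extended at one end at most, and the connectors are simple and pairwise disjoint. An extended rod, and every rod that shares a joint with it, belongs to a gap at distance at most $2$ from a site. By~\eqref{eq:far}, no connector goes through such a gap. So the extended rods are simple, and they meet their neighbors in $G(H_\varphi)$ only at the common joint.

Give each rod the parity of its gap. A foot joins rods of opposite parity. So does the joint on a connector, because the parities of the four sites alternate around $\gamma_C$.
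\end{proof}

Every assignment of $x_1,\dots,x_n$ determines an orientation of $H_\varphi$. In the ring of $x_i$, call the even columns \emph{sources} and the odd columns \emph{sinks} if $x_i$ is true, and conversely if $x_i$ is false. Direct each rod from its foot in a source to its foot in a sink; extensions inherit the direction of their rod.

\begin{lemma}\label{lem:cycles}
In the orientation determined by an assignment, every directed cycle contains the connectors of a clause that the assignment does not split.
\end{lemma}
\begin{proof}
Both strands of a source point up, both strands of a sink point down, and both strands of a gap point from the source to the sink. At a foot of a sink, both edges of the ring are incoming. So a directed path inside a ring stays within one gap and its two columns, and never returns to that gap after leaving it. In particular, no directed cycle lies in a ring.

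Consider a nontrivial directed path inside a ring with both ends on connectors. Each end is a crossing in a marked gap or an end of a site. By the above and~\eqref{eq:far}, both ends belong to the same marked gap. They cannot be the two crossings of a connector with the parallel strands of that gap. So the path leads from the source end of a site to its sink end, and it can be replaced by the site itself. After all such replacements, a directed cycle becomes a directed closed walk in the disjoint union of the curves $\gamma_C$. Hence it contains the connectors of some $\gamma_C$ that is coherently directed.

At the source end of a site, the host is directed up the column, so its extension points toward the site. At the sink end, the extension points away from the site. Thus the site and the two adjacent halves of connectors form a directed path. This path follows the sense in which we drew $\gamma_C$ if and only if the entrance is in a source, that is, if and only if the literal is true. So $\gamma_C$ is coherently directed only if the four literals of $C$ have the same value.
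\end{proof}

\begin{lemma}\label{lem:division}
For every $\varphi$, satisfiable or not, there is a division for $H_\varphi$ in which each region is drained by some orientation.
\end{lemma}
\begin{proof}
Let $R_3$ consist of the top disk and $m$ vertical strips hanging from it. Each strip covers column $16$ of one sector in all rings, and ends just below the lowest ring. This is a disk. For each clause $C$ separately, choose an assignment $\alpha_C$ that splits $C$; this is possible because its variables are distinct. In each ring whose variable is true under $\alpha_C$, enclose columns $1$ and $15$ of the sector of $C$ in two boxes, which reach sideways to the neighboring strips. Let $R_2$ be the union of all boxes, and let $R_1$ be the closure of the rest. The boundaries meet $H_\varphi$ only in gaps $1,14,15,16$ of the sectors, at most once on each strand, and all curves $\gamma_C$ lie in $R_1$.

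The orientation in which all variables are true makes every column in $R_3$ a source, so it drains $R_3$. Likewise, the orientation in which all variables are false drains $R_2$.

The set $H_\varphi\cap R_1$ has one part in each sector, and no rod meets two parts. The part in the sector of $C$ consists of $\gamma_C$ and of one stretch of each ring. This stretch contains columns $2$ to $14$ if the variable is true under $\alpha_C$, and columns $1$ to $15$ if it is false. In both cases its first and last columns are sources for $\alpha_C$. For each $C$, direct the rods that meet this part according to $\alpha_C$, and direct the remaining rods arbitrarily. Then no edge enters $R_1$. Since $\alpha_C$ splits $C$, Lemma~\ref{lem:cycles} shows that the part of $C$ contains no directed cycle.
\end{proof}

The net and this division fit on a grid of size $O(m)\times O(n)$, and can be written down in polynomial time. Let $S$ be the $3$-sphere that Theorem~\ref{thm:net} associates with them. It has $O(mn)$ facets.

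The ring of $x_i$ gives a cycle $P_i$ in $G(H_\varphi)$. Its $2k$ edges are the feet of the ring, and they lie alternately in even and odd columns. A clause $C$ gives a cycle $K_C$, as follows. From each of the four cycles $P_i$ of its variables, delete the vertex that is the site of $C$, with its two edges. This leaves four paths with $2k-2$ edges each. The four joints on the connectors of $C$ join them into the cycle $K_C$.

\begin{lemma}\label{lem:rank}
As knots in $S$, these cycles satisfy $r(P_i)\ge k$ and $r(K_C)\ge4k-3$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:net}(a), the ring of $x_i$ is a diagram of $P_i$. A half-twist changes the colors of two strands by the map $(a,b)\mapsto(b,2b-a)$ or its inverse. The third power of this map is $(a,b)\mapsto(3b-2a,4b-3a)$, which is the identity over $\F_3$. So we may choose one color for each gap, give it to both strands of the gap, and extend over the columns. The crossing in gap $0$ is monochromatic and imposes no condition. This gives $3^k$ colorings.

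A diagram of $K_C$ consists of the four rings without the sites of $C$, together with the connectors of $C$. Color the rings as before, with one common color $a$ on the four gaps of these sites. Passing under two strands of color $b$ changes a color from $a$ to $2b-a$ and back to $a$. So the coloring extends over the connectors, and there are at least $3^{4k-3}$ colorings. Now apply Lemma~\ref{lem:fox}.
\end{proof}

\begin{proposition}\label{prop:sound}
If $S$ is shellable, then some assignment splits all clauses.
\end{proposition}
\begin{proof}
Fix a shelling. By Proposition~\ref{prop:dips} and Lemma~\ref{lem:rank}, at least $k$ of the $2k$ edges of $P_i$ are dips. No two dips are adjacent, so exactly every second edge is a dip. Thus the dips of $P_i$ are either the feet of the even columns or the feet of the odd columns. Let $x_i$ be true in the first case and false in the second. Then a literal is true if and only if the entrance of its site is a dip of its cycle $P_i$.

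Fix a clause $C$, and traverse $K_C$ so that the connectors are followed in the sense of $\gamma_C$. Let $Q\subset P_i$ be one of the four paths in $K_C$. In $P_i$, the first edge of $Q$ is adjacent to the entrance of the site, and the last edge of $Q$ is adjacent to the other end of the site. Call an edge of $Q$ \emph{early} if it is a dip of $P_i$. The path $Q$ has $k-1$ early edges. Exactly one of its two terminal edges is early: the last one if the literal is true, and the first one if it is false. An edge of $Q$ that is not early has an early neighbor in $Q$, so it is not a dip of $K_C$. Therefore each dip of $K_C$ is one of the $4k-4$ early edges, or one of the four joints on the connectors.

Suppose that the four literals have the same value. Then each of these four joints is adjacent in $K_C$ to an early edge: the preceding edge if all literals are true, and the following edge if all are false. This gives four disjoint pairs of adjacent edges, and each pair contains at most one dip of $K_C$. So $K_C$ has at most $4k-4$ dips. This contradicts Proposition~\ref{prop:dips}, since $r(K_C)\ge4k-3$.
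\end{proof}

\begin{theorem}\label{thm:hard}
Fix $d\ge3$, and let $S_\varphi$ be the $(d-3)$-fold suspension of $S$. Then $S_\varphi$ is a flag, balanced, constructible $d$-sphere with $O(mn)$ facets, which split into three shellable balls. It is shellable if and only if $\varphi$ is satisfiable. Consequently, shellability is NP-complete for $d$-spheres with these properties.
\end{theorem}
\begin{proof}
Let $d=3$. By Lemmas~\ref{lem:isnet} and~\ref{lem:division}, parts (c) and (d) of Theorem~\ref{thm:net} apply, and give the first assertion. If $\varphi$ is satisfiable, some assignment splits all clauses. Its orientation is acyclic by Lemma~\ref{lem:cycles}, so $S$ is shellable by Theorem~\ref{thm:net}(b). The converse is Proposition~\ref{prop:sound}.

Suspension doubles the number of facets, takes balls to balls, and preserves flagness, balancedness, constructibility and shellability. It also preserves unshellability, because a complex is the link of a vertex in its suspension. This gives the statements for $d>3$.

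Satisfiability of $3$-CNF formulas is NP-complete~\cite{GJ}, and $S_\varphi$ is computed in polynomial time, so the problem is NP-hard. It lies in NP, since a shelling can be checked in polynomial time.
\end{proof}

\begin{corollary}\label{cor:flag}
For every $d\ge3$ there are infinitely many flag and balanced $d$-spheres that are constructible but not shellable.
\end{corollary}
\begin{proof}
Take unsatisfiable formulas with more and more clauses. The sphere $S_\varphi$ has at least $2k=32m$ vertices.
\end{proof}

\begin{corollary}\label{cor:conp}
Fix $d\ge3$. Unless $\mathrm{NP}=\mathrm{coNP}$, there is no system of certificates of unshellability, of polynomial size and verifiable in polynomial time, that covers all flag, balanced, constructible, unshellable $d$-spheres.
\end{corollary}
\begin{proof}
A certificate for $S_\varphi$ would certify that $\varphi$ is unsatisfiable. This would put a coNP-complete problem in NP.
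\end{proof}

\begin{remark}
Both our $3$-spheres and the $13$-vertex sphere of~\cite{BM} split into three shellable balls. We do not know whether an unshellable $3$-sphere can split into two.
\end{remark}

\end{document}
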